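\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=red,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[equation]{Definition}
\newtheorem{exam}[equation]{Example}
\theoremstyle{remark}
\newtheorem{rmk}[equation]{Remark}

\newcommand{\A}{\mathbb A}
\newcommand{\PP}{\mathbb P}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\Psh}{\mathcal P}
\newcommand{\Ho}{\mathcal H}
\newcommand{\Hc}{\mathcal H_{\mathrm{cdh}}}
\DeclareMathOperator{\Rat}{Rat}
\DeclareMathOperator{\Sect}{Sec}
\DeclareMathOperator{\Sol}{Sol}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Map}{Map}
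\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator*{\colim}{colim}

\begin{document}

\title{The Unstable Zero Slice and Spaces of Rational Maps}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 14F42; Secondary 14M22, 14C15}
\keywords{Birational Invariants, Motivic Homotopy Theory, Rational Connectedness,
Spaces of Rational Maps, Unstable Slice Filtration}

\begin{abstract}
Over a field $k$ of characteristic zero, we identify the unstable zero slice of a
projective variety $X$ with an explicit ind-scheme: the space of nonzero solutions
in $k[t]$ of the homogeneous equations of $X$. The identification holds in the cdh
motivic homotopy category, and in the Morel--Voevodsky category after one
simplicial suspension. It is a case of an h-principle for rational maps into an
arbitrary proper scheme. For smooth $X$, we deduce that the space of solutions is
motivically contractible exactly when $X$ is $\A^1$-connected, and that its
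projectivization has the rational Chow groups of $\PP^\infty$ over $\bar k$ exactly
when $X$ is rationally connected. We also prove a motivic form of Gaitsgory's
contractibility conjecture for all smooth retract rational targets.
\end{abstract}

\maketitle

\section{Introduction}

The purpose of this paper is to identify the bottom stage of Pelaez's unstable
slice tower \cite{Pe} with a moduli space. We begin by recalling the two objects
which are to be compared, and then state the results.

\subsection*{Definitions and Notation}
Throughout, $k$ is a field of characteristic zero and $Sch_k$ is the category of
separated $k$-schemes of finite type. A \emph{smooth variety} is a nonempty,
connected, smooth object of $Sch_k$. Let $\Psh(k)$ be the $\infty$-category of
presheaves of spaces on smooth $k$-varieties. Equivalently, its objects are the
presheaves on smooth $k$-schemes which take finite disjoint unions to products.
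All colimits are homotopy colimits. A presheaf on $Sch_k$, for instance a singular
scheme or an ind-scheme, defines an object of $\Psh(k)$ by restriction.

We write $\Ho$ for the unpointed Morel--Voevodsky category \cite{MV}, which is a
localization of $\Psh(k)$. We write $\Hc$ for the further localization in which
the blowup square of a smooth variety along a smooth center becomes a pushout.
Motives and complex points are defined on $\Hc$.

A presheaf in $\Psh(k)$ is \emph{birational} if it inverts the open immersions
between smooth varieties. Let $s_0:\Psh(k)\to\Psh(k)$ be the localization onto the
birational presheaves. The tower of \cite{Pe} is obtained by inverting open
immersions according to the codimension of the complement, and its bottom stage,
the \emph{unstable zero slice}, sends $X_+$ to $(s_0X)_+$ (see
Section~\ref{sec.cat}). For smooth proper $X$, the components of $s_0X$ are the
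classes of Manin's $R$-equivalence \cite{AM,KS,CK}. For the zero slice of a
spectrum there is Levine's formula in terms of semilocal simplices \cite{Le}. The
space $s_0X$ itself is defined only by a universal property.

On the other hand, let $B$ be a smooth geometrically connected variety of positive
dimension. For a scheme $Y$, let $\Rat(B,Y)$ be the space of rational maps from
$B$ to $Y$. A family over $S$ is a morphism to $Y$ defined on an open subset of
$S\times B$ which meets every fibre over $S$. Such spaces were studied by
Gaitsgory \cite{Ga}, following Beilinson and Drinfeld, and in the present form by
Barlev \cite{Ba}. For a curve $B$, they proved that $\Rat(B,Y)$ has the homology
of a point when $Y$ is a connected quasi-projective variety covered by open
subsets of affine space. Gaitsgory conjectured that it suffices for $Y$ to be
smooth and rational \cite[\S1.8]{Ga}.

Finally, let $X\subseteq\PP^N_k$ be a closed subscheme. For $d\geq0$ put
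\[
 \Sol_d(X)=\{\,f\in k[t]^{N+1}\smallsetminus\{0\}\ :\ \deg f_i\leq d,\
 F(f)=0\text{ for every equation $F$ of $X$}\,\}.
\]
This is a closed subscheme of a punctured affine space. Its quotient
$Q_d(X)=\Sol_d(X)/\Gm$ is the projective scheme of quasi-maps of degree $d$ from
$\PP^1$ to $X$. Let $\Sol(X)$ and $Q(X)$ be the unions over $d$.

Our main theorem requires no rationality hypothesis.

\begin{thm}\label{thm.A}
Let $X$ be a proper $k$-scheme.
\begin{enumerate}
\item For every $B$ as above, there is a natural equivalence in $\Hc$
\[
 \Rat(B,X)\simeq\underline{\Map}(B,s_0X),
\]
where the right hand side is the presheaf $S\mapsto(s_0X)(S\times B)$.
\item If $X$ is closed in $\PP^N_k$, then $\Sol(X)\simeq s_0X$ in $\Hc$.
\end{enumerate}
After adding base points and applying one simplicial suspension, both equivalences
hold in the Morel--Voevodsky category.
\end{thm}

Thus the contractibility theorem of Gaitsgory reflects the vanishing of a zero
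slice. This point of view gives the following consequences.

\begin{thm}\label{thm.B}
Let $X\subseteq\PP^N_k$ be a smooth projective variety.
\begin{enumerate}
\item $\Sol(X)$ is contractible in $\Hc$ if and only if $X$ is $\A^1$-connected.
In that case $\Rat(B,X)$ is contractible for every $B$.
\item Assume $k=\bar k$. Then $X$ is rationally connected if and only if
\[
 \deg:\colim_d CH_r(Q_d(X))_\Q\longrightarrow\Q
\]
is an isomorphism for every $r\geq0$.
\end{enumerate}
Moreover, $\Rat(B,U)$ is contractible in $\Hc$ for every smooth retract rational
variety $U$, proper or not.
\end{thm}

To put (2) in context, let $X$ be a smooth hypersurface of degree $e\leq N$. Then
$Q_d(X)$ is defined by $ed+1$ equations of degree $e$ in $(N+1)(d+1)$ variables.
If $e^2>N+1$ and $d$ is large, the sum of the degrees exceeds the number of
variables, so the classical results on equations of low degree do not apply.
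Statement (1) shows that rational connectedness is not sufficient for motivic
contractibility. This is in contrast with homological questions about one-cycles,
for which rational connectedness has recently been shown to suffice \cite{TX}.

The proof of Theorem \ref{thm.A} rests on two facts.
\begin{description}
\item[F1] For proper $X$, the map $X\to s_0X$ is built, already in presheaves, out
of \emph{proper} birational morphisms.
\item[F2] The functor $\Rat(B,-)$ takes proper birational morphisms of smooth
varieties to equivalences in $\Hc$.
\end{description}
Properness is essential here, since $\Rat(B,-)$ does not invert open immersions in
general: for the complement $U$ of a point in an elliptic curve one has
$\Rat(\A^1,U)=U$. The first fact follows from a cofinality argument of the kind
used by Kahn--Sujatha \cite{KS} and Cisinski--Kahn \cite{CK}. For the second, we
observe that the cdh stalks of $\Rat(B,Y)$ are the points of $Y$ with values in
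certain valuation rings. Consequently $\Rat(B,-)$ preserves blowup squares.

The results concern only the zero slice. The suspension in Theorem \ref{thm.A}
cannot be omitted (Example \ref{ex.nis}). We use resolution of singularities
\cite{Hi} throughout.

The paper is organized as follows. Section \ref{sec.cat} collects what we need
about the categories involved and proves F1 (Proposition \ref{prop.cells}).
Section \ref{sec.sec} introduces spaces of rational sections and proves F2
(Theorem \ref{thm.bir}). Section \ref{sec.main} contains the h-principle, in a
version which allows nonconstant targets, and the contractibility statements
(Theorems \ref{thm.main} and \ref{thm.retr}). Section \ref{sec.chow} treats
motives and Chow groups (Theorem \ref{thm.chow}). Section \ref{sec.top} describes
the complex points of the zero slice (Theorems \ref{thm.top} and \ref{thm.tsen}).
In Section \ref{sec.comp} we compute the zero slice of every surface which is not
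uniruled.

\section{Birational and cdh Motivic Homotopy Categories}\label{sec.cat}

In this section we recall the known properties of $\Hc$ and $s_0$, and describe
the zero slice of a proper scheme in terms of proper varieties. A class of maps is
called \emph{saturated} if it is closed under pushouts, colimits and the two out
of three property. The maps inverted by a colimit preserving functor form such a
class. The maps inverted by the localization at a set of maps form the saturated
class generated by that set \cite[Prop.~5.5.4.15]{Lu}.

An \emph{abstract blowup square} is given by a closed subscheme $Z\subseteq Y$ and
a proper map $Y'\to Y$ which is an isomorphism over $Y\smallsetminus Z$. We put
$Z'=Z\times_YY'$.

\begin{thm}[Voevodsky {\cite{V1}, \cite[\S4]{V2}}]\label{thm.voe}
\leavevmode
\begin{enumerate}
\item Restriction to smooth varieties identifies $\Hc$ with the localization of
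presheaves on $Sch_k$ at the cdh-local equivalences and the projections
$Y\times\A^1\to Y$.
\item Consider an $\A^1$-invariant functor from $Sch_k$ to a presentable
$\infty$-category, which sends $\emptyset$ to an initial object and sends
Nisnevich squares and abstract blowup squares to pushouts. Then it extends to a
colimit preserving functor on $\Hc$.
\item If a map $f$ in $\Ho$ becomes an equivalence in $\Hc$, then
$S^1\wedge f_+$ is an equivalence in the pointed Morel--Voevodsky category.
\end{enumerate}
\end{thm}

For a presheaf of sets $P$ on $Sch_k$ and a $k$-algebra $V$, let $P(V)$ be the
colimit of $P(\Spec R)$ over the finitely generated subalgebras $R\subseteq V$.
Henselian valuation rings form a conservative family of points for the cdh
topology \cite{GK}. Together with Theorem \ref{thm.voe}(1), this gives:

\begin{lem}\label{lem.points}
A map of presheaves of sets on $Sch_k$ which is bijective on all valuation rings
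containing $k$ is an equivalence in $\Hc$.
\end{lem}

Every birational presheaf in $\Psh(k)$ is an $\A^1$-invariant Nisnevich sheaf. For
presheaves of sets this is due to Asok--Morel \cite[Lem.~6.1.2]{AM} and
Colliot-Th\'el\`ene \cite[App.~A]{KS}. For spaces, see \cite{CR,CK} and, in the
form used here, \cite[Thm.~2.2.2]{Ma}. Hence $s_0$ is also the localization of
$\Ho$ at the dense open immersions. Since $k$ is perfect, it is the unpointed form
of Pelaez's zero slice \cite[\S\S2--3]{Pe}.

A birational presheaf inverts birational morphisms and, being $\A^1$-invariant, it
inverts projective bundles. It therefore takes smooth blowup squares to pullbacks,
and so is a local object for $\Hc$.

\begin{prop}[{\cite{AM,KS,CK}}]\label{prop.pi0}
Let $X$ be a smooth proper variety. Then $\pi_0(s_0X)(S)=X(k(S))/R$ for every
smooth variety $S$. Moreover, $s_0X\simeq\ast$ if and only if $X$ is
$\A^1$-connected.
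\end{prop}
\begin{proof}
The presheaf $\pi_0s_0X$ is the universal birational presheaf of sets under $X$,
and the formula is \cite[Thm.~6.6.3]{KS}. By \cite[Thm.~2.4.3]{AM}, $X$ is
$\A^1$-connected exactly when all these sets have one element. In that case
$\Map(s_0X,s_0X)=(s_0X)(X)$ is connected and $s_0X$ has a point, so the identity
of $s_0X$ is homotopic to a constant map.
\end{proof}

\begin{prop}\label{prop.cells}
Let $X$ be a proper $k$-scheme. Then $X\to s_0X$ belongs to the saturated class of
$\Psh(k)$ generated by the birational morphisms between smooth proper varieties.
\end{prop}
\begin{proof}
Let $\iota$ be the inclusion of smooth proper varieties into smooth varieties, and
let $\iota_!$ be the left adjoint of the restriction $\iota^*$. For a presheaf $P$
on smooth proper varieties, $(\iota_!P)(S)$ is the colimit of $P(Y)$ over the
morphisms $S\to Y$ with $Y$ smooth and proper.

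The smooth compactifications of $S$ are ordered by domination. Given a morphism
$f:S\to Y$ with $Y$ any proper scheme, those compactifications to which $f$
extends form a nonempty cofiltered ordered set, and the extension is unique.
Indeed, given $\bar S_1$ and $\bar S_2$, we may resolve the closure of $S$ in
$\bar S_1\times\bar S_2\times Y$ without changing $S$. By the cofinality
criterion \cite[Thm.~4.1.3.1]{Lu}, we obtain a filtered colimit over the smooth
compactifications:
\begin{equation}\label{eq.kan}
 (\iota_!P)(S)\simeq\colim_{\bar S}P(\bar S).
\end{equation}
For $P=\iota^*X$, the same observation shows that $\iota_!\iota^*X\simeq X$.

Let $\iota^*X\to P'$ be the localization at birational morphisms, formed in
presheaves on smooth proper varieties. The functor $\iota_!$ preserves colimits
and representables, so $X\to\iota_!P'$ lies in the class of the statement. In
particular it is inverted by $s_0$. It remains to see that $\iota_!P'$ is
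birational. By \eqref{eq.kan}, the map $P'(\bar S)\to(\iota_!P')(S)$ is an
equivalence for each smooth compactification $\bar S$ of $S$. The conclusion
follows, since $\bar S$ also compactifies every nonempty open subset of $S$.
\end{proof}

\section{Spaces of Rational Sections}\label{sec.sec}

In this section we define spaces of rational sections, relate them to spaces of
polynomial solutions, and prove their birational invariance. We fix a smooth
geometrically connected $k$-variety $B$ of positive dimension, and put $K=k(B)$.

For $S\in Sch_k$, let $\mathcal D(S)$ be the set of open subsets
$W\subseteq S\times B$ which surject onto $S$. The fibres of $S\times B\to S$ are
irreducible, so $\mathcal D(S)$ is closed under finite intersections. It is also
stable under base change in $S$. For $s\in S$, let $\eta_s$ be the generic point
of the fibre over $s$. We write $W_K=W\times_B\Spec K$, an open subset of $S_K$
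which contains every $\eta_s$.

\begin{defi}\label{def.sec}
For $Y\in Sch_K$ and $Y_0\in Sch_k$, we define presheaves of sets on $Sch_k$ by
\[
 \Sect(Y)(S)=\colim_{W\in\mathcal D(S)}Y(W_K),\qquad
 \Rat(B,Y_0)(S)=\colim_{W\in\mathcal D(S)}Y_0(W).
\]
\end{defi}

By spreading out, $\Rat(B,Y_0)=\Sect((Y_0)_K)$. These presheaves do not change if
we shrink $B$, so in this section we assume that $B=\Spec A$ is affine. If $S$ is
a smooth variety, then $W$ and $W_K$ are smooth varieties over $k$ and $K$. Thus
the same formulas define functors
\begin{equation}\label{eq.functors}
 \Sect:\Psh(K)\to\Psh(k),\qquad \Rat(B,-):\Psh(k)\to\Psh(k).
\end{equation}
Both preserve colimits, because they are filtered colimits of evaluations.

\begin{rmk}\label{rmk.open}
The projection $S\times B\to S$ is open. Hence every open neighborhood of $\eta_s$
belongs to $\mathcal D(S')$ for an open neighborhood $S'$ of $s$.
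\end{rmk}

\begin{lem}\label{lem.stalk}
Let $V\supseteq k$ be a valuation ring with maximal ideal $\mathfrak m$. Let
$V(K)$ be the localization of $V\otimes_kK$ at the prime ideal
$\mathfrak m\otimes_kK$. Then $V(K)$ is a valuation ring, and
$\Sect(Y)(V)=Y(V(K))$ for all $Y\in Sch_K$.
\end{lem}
\begin{proof}
The rings $V\otimes K$ and $(V/\mathfrak m)\otimes K$ are domains, because $B$ is
geometrically integral. Expand a nonzero element of $V\otimes K$ in a $k$-basis of
$K$, and factor out a coefficient of least valuation. The remaining factor is not
in $\mathfrak m\otimes K$. So every element of $V(K)$ is a unit times an element
of $V$, and $V(K)$ is a valuation ring.

For $R\subseteq V$ finitely generated, let $s\in\Spec R$ be the center of $V$. In
the colimit over $R$ we may replace $\Spec R$ by principal open neighborhoods of
$s$. By Remark \ref{rmk.open}, $\Sect(Y)(V)$ is therefore the colimit over $R$ of
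$Y(\mathcal O_{\Spec R\times B,\eta_s})$. The colimit of these local rings is
$V(K)$, and $Y$ is of finite presentation.
\end{proof}

\begin{prop}\label{prop.exc}
\leavevmode
\begin{enumerate}
\item The functor $\Sect$ takes the square of an open covering $Y=Y_1\cup Y_2$ to
a pushout in $\Ho$.
\item The functor $\Sect$ takes abstract blowup squares to pushouts in $\Hc$.
\end{enumerate}
\end{prop}
\begin{proof}
Since $\Sect$ preserves monomorphisms, in both cases the pushout of presheaves of
sets is a homotopy pushout.

(1): The pushout is the union of $\Sect(Y_1)$ and $\Sect(Y_2)$ in $\Sect(Y)$. A
section sends $\eta_s$ into $Y_1$ or $Y_2$. By Remark \ref{rmk.open}, the
inclusion of the union is Zariski locally surjective.

(2): Let $V'$ be a valuation ring over $K$. A $V'$-point of $Y$ either factors
through $Z$, or has its generic point outside $Z$. In the second case it lifts
uniquely to $Y'$, by the valuative criterion. Hence
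$Y(V')=Y'(V')\sqcup_{Z'(V')}Z(V')$. Now apply Lemmas \ref{lem.stalk} and
\ref{lem.points}.
\end{proof}

Next we clear denominators.

\begin{defi}\label{def.sol}
Let $Y\subseteq\PP^N_K$ be locally closed. For a smooth variety $S$, let
$\Sol_B(Y)(S)$ be the set of tuples $f\in(\mathcal O(S)\otimes_kA)^{N+1}$ such
that, for some $W\in\mathcal D(S)$, the $f_i$ have no common zero on $W_K$ and
$[f]:W_K\to\PP^N_K$ factors through $Y$.
\end{defi}

If $X$ is closed in $\PP^N_k$, then $\Sol_{\A^1}(X_K)$ is the presheaf defined by
the ind-scheme $\Sol(X)$ of the introduction.

Fix $\tau\in A\smallsetminus k$. Fix also a discrete valuation $v$ of the field
$K\otimes_k\bar k$ which is trivial on $\bar k$ and has $v(\tau)<0$. On a finite
dimensional $\bar k$-subspace, $v$ takes only finitely many values.

The next lemma is a form of the standard argument with complements of infinite
codimension (compare \cite{Ga} and \cite[\S4.2]{MV}).

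\begin{lem}\label{lem.contr}
If $U\subseteq\PP^N_K$ is open and nonempty, then $\Sol_B(U)\simeq\ast$ in $\Ho$.
\end{lem}
\begin{proof}
Let $L\subset A$ be a finite dimensional subspace. The tuples with entries in
$\mathcal O(S)\otimes L$ form a subpresheaf $U_L$ of $\Sol_B(U)$. By Remark
\ref{rmk.open}, it is an open subscheme of the affine space $L^{N+1}$. Its
$\bar k$-points are the nonzero $f\in(L\otimes\bar k)^{N+1}$ with
$[f]\in U(K\otimes\bar k)$.

Choose a nonzero form $h$ over $K$, of degree $e\geq1$, with
$\{h\neq0\}\subseteq U$. Choose $g\in k^{N+1}$ with $h(g)\neq0$. For
$f\in(L\otimes\bar k)^{N+1}$ and $\mu\in\bar k^\times$ we have
\[
 h\big((1-\mu)f+\mu\tau^ng\big)=\mu^e\tau^{ne}h(g)+\sum_{j<e}\tau^{nj}c_j,
\]
where the $c_j$ lie in a finite dimensional $\bar k$-space independent of
$f,\mu,n$. For $n$ large the first term has strictly smaller valuation than the
others, so the sum is nonzero. Thus $(f,\mu)\mapsto(1-\mu)f+\mu\tau^ng$ is a
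morphism $U_L\times\A^1\to U_{L'}$ for every $L'\supseteq L+k\tau^n$. It is a
homotopy from the inclusion to a constant map.

Since $A$ has countable dimension, $\Sol_B(U)$ is the colimit of a sequence of
schemes $U_L$ whose transition maps factor through $\ast$ in $\Ho$. Such a colimit
is contractible.
\end{proof}

\begin{prop}\label{prop.sol}
For $Y\subseteq\PP^N_K$ locally closed, the map $\Sol_B(Y)\to\Sect(Y)$ given by
$f\mapsto[f]$ is an equivalence in $\Ho$.
\end{prop}
\begin{proof}
Let $\mathsf M=\Sol_B(\PP^0_K)$. This is the multiplicative monoid of functions on
$S\times B$ which vanish identically on no fibre. It acts on $\Sol_B(Y)$, and it
is contractible by Lemma \ref{lem.contr}. Let $T$ be the realization of the bar
construction $[n]\mapsto\mathsf M^n\times\Sol_B(Y)$. The map from the constant
simplicial object $\Sol_B(Y)$ is an equivalence in each degree, so
$\Sol_B(Y)\to T$ is an equivalence in $\Ho$.

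Let $S$ be a smooth variety. Since $\mathcal O(S)\otimes A$ is a domain, $T(S)$ is
the nerve of the preordered set $\Sol_B(Y)(S)$ in which $f\leq af$ for
$a\in\mathsf M(S)$. Suppose that $[f]=[g]$, so that $f_ig_j=f_jg_i$. Choose $L$ as
above with all entries of $f$ and $g$ in $\mathcal O(S)\otimes L$, and put
$\lambda(x)=\sum_i\tau^{ni}x_i$. For $n$ large and $x\in(L\otimes\bar k)^{N+1}$,
the nonzero terms of $\lambda(x)$ have distinct valuations. Hence $\lambda(f)$ and
$\lambda(g)$ belong to $\mathsf M(S)$, and $\lambda(g)f=\lambda(f)g$ is a common
upper bound of $f$ and $g$. So the nonempty fibres of $f\mapsto[f]$ are directed,
and $T$ is objectwise equivalent to the image of $\Sol_B(Y)$ in $\Sect(Y)$.

Finally, let $\sigma\in\Sect(Y)(S)$ with $S$ affine, and let $s\in S$. On the
local ring of $S\times B$ at $\eta_s$, the section $\sigma$ is given by a
unimodular tuple. Clearing denominators and using Remark \ref{rmk.open}, we see
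that $\sigma$ lies in the image over a neighborhood of $s$. Thus the inclusion of
the image is a Zariski local isomorphism.
\end{proof}

\begin{lem}\label{lem.bundle}
Let $E\to Z$ be the projectivization of a vector bundle of rank $r+1\geq1$ on
$Z\in Sch_K$. Then $\Sect(E)\to\Sect(Z)$ is an equivalence in $\Ho$.
\end{lem}
\begin{proof}
Let $P\subseteq\Sect(Z)$ consist of the sections along which the bundle is trivial
on some $W_K$. By Remark \ref{rmk.open} this inclusion is Zariski locally
surjective, and so is its pullback $P'\subseteq\Sect(E)$. It suffices to treat
$P'\to P$.

Write $P$ as a colimit of smooth varieties $S$. Colimits of presheaves commute
with pullback, so $P'\to P$ is the colimit of the maps $P'\times_PS\to S$. Each of
these is isomorphic to the projection $S\times\Sect(\PP^r_K)\to S$, which is an
equivalence by Lemma \ref{lem.contr} and Proposition \ref{prop.sol}.
\end{proof}

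We can now prove the main result of this section.

\begin{thm}\label{thm.bir}
If $f:Y'\to Y$ is a proper birational morphism of smooth $K$-varieties, then
$\Sect(f)$ is an equivalence in $\Hc$.
\end{thm}
\begin{proof}
Suppose first that $f$ is the blowup of a smooth connected center $Z$, with
exceptional divisor $E$. By Proposition \ref{prop.exc}(2), $\Sect(f)$ is a pushout
of $\Sect(E)\to\Sect(Z)$, which is an equivalence by Lemma \ref{lem.bundle}.

In general, by elimination of indeterminacy there is a proper birational
$g:Y''\to Y'$ such that $fg$ is a composition of such blowups. In the same way
there is $h:Y'''\to Y''$ such that $gh$ is a composition of such blowups. Then
$\Sect(g)$ has a left and a right inverse. So it is an equivalence, and hence so
is $\Sect(f)$.
\end{proof}

\section{The Zero Slice of a Proper Scheme}\label{sec.main}

In this section we combine the two previous sections to prove Theorem \ref{thm.A}
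and the contractibility statements of Theorem \ref{thm.B}.

\begin{thm}\label{thm.main}
\leavevmode
\begin{enumerate}
\item Let $X$ be a proper $K$-scheme. The map $X\to s_0X$ in $\Psh(K)$ induces an
equivalence in $\Hc$ from $\Sect(X)$ to the birational presheaf
$S\mapsto(s_0X)(S_K)$.
\item Let $X$ be a proper $k$-scheme. The map $X\to s_0X$ in $\Psh(k)$ induces an
equivalence in $\Hc$ from $\Rat(B,X)$ to the birational presheaf
$\underline{\Map}(B,s_0X)$.
\end{enumerate}
\end{thm}
\begin{proof}
(1): The composite of $\Sect:\Psh(K)\to\Psh(k)$ with the localization to $\Hc$
preserves colimits, so the maps which it inverts form a saturated class. By
Theorem \ref{thm.bir}, this class contains the birational morphisms of smooth
proper $K$-varieties. By Proposition \ref{prop.cells}, applied over $K$, it
contains $X\to s_0X$.

Since $s_0X$ is birational, the restriction $(s_0X)(S_K)\to(s_0X)(W_K)$ is an
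equivalence for every $W\in\mathcal D(S)$. Passing to the filtered colimit, we get
$\Sect(s_0X)(S)\simeq(s_0X)(S_K)$, and this is birational in $S$.

(2): We apply the same argument to the second functor in \eqref{eq.functors}. It
inverts birational morphisms of smooth proper $k$-varieties by Theorem
\ref{thm.bir}, since $\Rat(B,Y)=\Sect(Y_K)$. Then we use Proposition
\ref{prop.cells} over $k$.
\end{proof}

\begin{cor}\label{cor.sol}
Let $X\subseteq\PP^N_k$ be closed. For every $m\geq1$ there are equivalences in
$\Hc$
\[
 \Sol_{\A^m}(X_{k(\A^m)})\longrightarrow\Rat(\A^m,X)\longrightarrow s_0X .
\]
In particular $\Sol(X)\simeq s_0X$. Moreover, $Q(X)\simeq s_0X\times\PP^\infty$.
\end{cor}
\begin{proof}
The first assertion follows from Proposition \ref{prop.sol}, Theorem
\ref{thm.main}(2) and the $\A^1$-invariance of $s_0X$.

Since $\Sol_d(X)\to Q_d(X)$ is a Zariski locally trivial $\Gm$-torsor, $Q(X)$ is
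the homotopy quotient of $\Sol(X)$ by $\Gm$. The equivalence
$\Sol(X)\to\Rat(\A^1,X)$ is equivariant for the trivial action on the target.
Taking bar constructions, we obtain $Q(X)\simeq\Rat(\A^1,X)\times B\Gm$. Finally,
$B\Gm\simeq\PP^\infty$ \cite[\S4.3]{MV}.
\end{proof}

Together with Theorem \ref{thm.voe}(3), this proves Theorem \ref{thm.A}. Theorem
\ref{thm.B}(1) then follows from Proposition \ref{prop.pi0}. In the same way,
$\Sect(X)$ is contractible for every smooth proper $\A^1$-connected variety $X$
over $K$.

The next result says that the passage from $X$ to $s_0X$ affects only the locus
swept out by rational curves.

\begin{prop}\label{prop.locus}
Let $X$ be a proper $k$-scheme, and let $N_1\subseteq N_2\subseteq\cdots$ be
closed subschemes. Assume that, for every field $F\supseteq k$, every point of
$X(F(t))\smallsetminus X(F)$ lies in some $N_i(F(t))$. Then the natural map
$\colim_i\,(X\sqcup_{N_i}s_0N_i)\to s_0X$ is an equivalence in $\Hc$.
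\end{prop}
\begin{proof}
By Theorem \ref{thm.main}(2), we may replace $s_0$ with $\Rat(\A^1,-)$. Let $V$ be
a valuation ring with fraction field $F$. Lemma \ref{lem.stalk} and properness
give $X(V)=X(F)$ and $\Rat(\A^1,X)(V)=X(F(t))$, and similarly for $N_i$. By
hypothesis $X(F(t))$ is the union of $X(F)$ and $\bigcup_iN_i(F(t))$, and these
two sets meet in $\bigcup_iN_i(F)$. We conclude by Lemma \ref{lem.points}.
\end{proof}

We turn to targets which need not be proper. Call a variety \emph{plain} if it is
covered by open subsets isomorphic to open subsets of affine space. The following
fact goes back to Gromov and is proved in \cite{BHSV}. We recall the argument,
since we need it over the field $K$.

\begin{lem}\label{lem.plain}
The blowup of a plain $K$-variety along a smooth subvariety is plain.
\end{lem}
\begin{proof}
We may assume that the center $Z$ is closed in an open subset of $\A^n$ and has
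dimension $d\leq n-2$. Let $\bar Z$ be its closure in $\A^n$. Let $x$ be a closed
point of the exceptional divisor, lying over $z\in Z$. Each geometric point $x_j$
of $x$ determines a geometric point $z_j$ of $z$ and a subspace
$L_j\supset T_{z_j}Z$ of dimension $d+1$.

A general linear projection $\pi:\A^n\to\A^{d+1}$ is finite on $\bar Z$, is
injective on each $L_j$, and satisfies $\pi^{-1}\pi(z_j)\cap\bar Z=\{z_j\}$. We
can choose it over the infinite field $K$. Over a small affine neighborhood $O$ of
$\pi(z)$, it embeds $\bar Z$ as a smooth hypersurface $\{h=0\}$. After translating
the fibre coordinates $y_i$ by functions on $O$, the ideal of $\bar Z$ in
$O\times\A^{n-d-1}$ becomes $(h,y_1,\dots,y_{n-d-1})$. The chart of the blowup
with fibre coordinates $y_i/h$ is isomorphic to $O\times\A^{n-d-1}$. It contains
$x$, because $dh$ does not vanish on $L_j$.
\end{proof}

Recall that $U$ is \emph{retract rational} if there are nonempty open subsets
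$U_0\subseteq U$ and $P_0\subseteq\PP^n$, and morphisms $U_0\to P_0\to U$ whose
composite is the inclusion.

\begin{thm}\label{thm.retr}
If $U$ is a smooth retract rational $K$-variety, then $\Sect(U)\simeq\ast$ in
$\Hc$. In particular, $\Rat(B,U)\simeq\ast$ for every smooth retract rational
$k$-variety $U$.
\end{thm}
\begin{proof}
If $Y$ is a nonempty open subset of affine space, then $\Sect(Y)\simeq\ast$ by
Lemma \ref{lem.contr} and Proposition \ref{prop.sol}. The same holds for every
plain variety, by Proposition \ref{prop.exc}(1) and induction on the number of
charts: the last chart meets the union of the others in a nonempty open subset of
affine space.

Now let $\bar U$ be a smooth compactification of $U$. There is a composition
$P\to\PP^n$ of blowups with smooth centers, which is an isomorphism over $P_0$,
such that $P_0\to U$ extends to $\rho:P\to\bar U$. There is also a birational
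morphism $\pi:\bar U'\to\bar U$ of smooth proper varieties such that $U_0\to P_0$
extends to $j:\bar U'\to P$. We have $\rho j=\pi$, since this holds generically.
By Theorem \ref{thm.bir}, the composite
\[
 \Sect(\pi^{-1}U)\to\Sect(\rho^{-1}U)\to\Sect(U)
\]
is an equivalence. The variety $\rho^{-1}U$ is plain by Lemma \ref{lem.plain}, so
$\Sect(U)$ is a retract of a contractible object.
\end{proof}

\section{Transfers and Chow Groups}\label{sec.chow}

In this section we pass to Voevodsky's effective motives and determine when the
schemes $Q_d(X)$ have, in the limit, the Chow groups of projective space.

By \cite[\S4.1]{V0} and Theorem \ref{thm.voe}(2), the motive of a scheme extends
to a colimit preserving functor $M:\Hc\to DM^{\mathrm{eff}}(k)$. For
$\mathcal X\in\Hc$ and $r\geq0$, put
\[
 CH_r(\mathcal X)=\Hom(\Z(r)[2r],M(\mathcal X)).
\]
This functor commutes with filtered colimits. On proper schemes it is the usual
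Chow group, with its pushforward. If $N$ is closed in a proper scheme $Z$, then
$CH_r(Z/N)=CH_r(Z\smallsetminus N)$ for $r\geq1$ \cite[\S\S4.1--4.2]{V0}.

\begin{prop}\label{prop.motive}
Let $X\subseteq\PP^N_k$ be a smooth projective variety.
\begin{enumerate}
\item If $X$ is $\A^1$-connected, then $M(Q(X))\cong M(\PP^\infty)$. Hence
$\colim_dCH_r(Q_d(X))\cong\Z$ for all $r\geq0$.
\item If $M(\Sol(X))\to\Z$ is an isomorphism, then $X$ is universally
$CH_0$-trivial.
\end{enumerate}
\end{prop}
\begin{proof}
(1) follows from Corollary \ref{cor.sol} and Proposition \ref{prop.pi0}.

(2): The assignment $\mathcal F(S)=CH_0(X_{k(S)})$ is a birational sheaf with
transfers \cite[Thm.~2.2]{HK}. For every $\mathcal X\in\Psh(k)$ we have
$\Map(M(\mathcal X),\mathcal F)\simeq\Map(\mathcal X,\mathcal F)$, since both
sides take colimits to limits and they agree on smooth varieties. Therefore
\[
 \mathcal F(X)=\Map(s_0X,\mathcal F)=\Map(M(\Sol(X)),\mathcal F)
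 =\mathcal F(\Spec k).
\]
So the class of the generic point in $CH_0(X_{k(X)})$ comes from $CH_0(X)$. This
is an integral decomposition of the diagonal.
\end{proof}

With rational coefficients, the relevant condition is rational connectedness.

\begin{thm}\label{thm.chow}
Assume $k=\bar k$, and let $X\subseteq\PP^N_k$ be a smooth projective variety.
Then $X$ is rationally connected if and only if
$\deg:\colim_dCH_r(Q_d(X))_\Q\to\Q$ is an isomorphism for every $r\geq0$.
\end{thm}
\begin{proof}
Fix $x_0\in X(k)$. The degree is surjective, since $Q_d(X)$ contains the linear
space $Q_d(x_0)=\PP^d$. So the condition says that $CH_r(Q(X))_\Q$ has dimension
one. We identify $Q(X)$ with $s_0X\times\PP^\infty$ by Corollary \ref{cor.sol}.

($\Rightarrow$): Let $Y\subseteq Q_d(X)$ be a closed subvariety of dimension $r$,
and let $Y_1\to Y$ be a projective resolution. By Proposition \ref{prop.pi0}, the
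homotopy class of $Y_1\to Q(X)\to s_0X$ is an element of $X(k(Y))/R$. Over an
algebraically closed field, any two points of $X$ are joined by a rational curve
\cite[Thm.~IV.3.10]{Ko}. Hence this element becomes the class of $x_0$ over a
finite extension of $k(Y)$.

Choose a generically finite morphism $Y_2\to Y_1$ from a smooth projective variety
with this function field. Then $Y_2\to s_0X$ is homotopic to the constant map
$x_0$. So $Y_2\to Q(X)$ factors in $\Hc$ through $\{x_0\}\times\PP^\infty$.
Pushing forward $[Y_2]$, we find that a positive multiple of $[Y]$ lies in the
image of $CH_r(\PP^\infty)=\Z$. The classes $[Y]$ generate $CH_r(Q(X))$, so its
rank is one.

($\Leftarrow$): Suppose that $X$ is not rationally connected. The maximal
rationally connected fibration gives a birational morphism $X'\to X$ and a
surjection $X'\to Z$ of smooth projective varieties, where $r=\dim Z\geq1$ and $Z$
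is not uniruled \cite[\S IV.5]{Ko}, \cite[Cor.~1.4]{GHS}.

The scheme of nonconstant morphisms $\PP^1\to Z$ has countably many irreducible
components, and none of the corresponding families dominates $Z$. So there are
closed subschemes $N_i\subsetneq Z$ as in Proposition \ref{prop.locus}. Collapsing
each $s_0N_i$ to a point, we get a map $s_0Z\to\colim_iZ/N_i$ under $Z$. The
fundamental class of $Z$ is nonzero in
$\colim_iCH_r(Z\smallsetminus N_i)_\Q$, and hence in $CH_r(s_0Z)_\Q$.

Choose an $r$-dimensional subvariety of $X'$ which surjects onto $Z$. Its class
$\alpha$ in $CH_r(s_0X')_\Q=CH_r(s_0X)_\Q$ is nonzero, as we see by mapping to
$s_0Z$. The projection $CH_r(Q(X))_\Q\to CH_r(s_0X)_\Q$ has a section, so its
image contains $\alpha$. Since $r\geq1$, its kernel contains the nonzero class of
$\{x_0\}\times\PP^r$. Thus $CH_r(Q(X))_\Q$ has dimension at least two.
\end{proof}

\begin{rmk}
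Theorem \ref{thm.chow} concerns the ordinary Chow groups. We do not know whether
the whole rational motive of $\Sol(X)$ is trivial for every rationally connected
$X$.
\end{rmk}

\section{Comparison with the Classical Topology}\label{sec.top}

In this section $k=\C$. Pelaez shows that if one inverts the dense open immersions
\emph{after} taking complex points, the result is the zeroth Postnikov section
\cite[\S6]{Pe}. We describe what happens when the two operations are performed in
the other order.

The functor $Y\mapsto Y(\C)$ satisfies the hypotheses of Theorem
\ref{thm.voe}(2). For abstract blowup squares this holds because algebraic pairs
are triangulable and proper surjections are quotient maps. Let $\C_R$ be its
extension to $\Hc$. On a presheaf $P$ over $Sch_\C$ it is given by
$\C_R(P)=\colim_{S\to P}S(\C)$.

\begin{thm}\label{thm.top}
Let $X\subseteq\PP^N_\C$ be closed, and let $m\geq1$. Consider the space of
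nonzero solutions in $\C[t_1,\dots,t_m]^{N+1}$ of the equations of $X$, with the
direct limit topology. It is weakly equivalent to $\C_R(s_0X)$. In particular, its
weak homotopy type does not depend on $m$ or on the embedding, and for smooth $X$
it is a stable birational invariant.
\end{thm}
\begin{proof}
The space is an increasing union of complex algebraic sets along closed
embeddings, so it is their homotopy colimit. Now apply $\C_R$ to Corollary
\ref{cor.sol}. The last assertion holds because $s_0$ inverts dense open
immersions of smooth varieties and the projections $X\times\A^1\to X$.
\end{proof}

We deduce a homotopical form of Tsen's theorem. For $m=1$ it is a Lefschetz
theorem applied to Tsen's count of equations. The connectedness statement obtained
from this count was used by Tian and Zong \cite{TZ}. For $m\geq2$ the direct count
requires $\sum e_i^m\leq N$, and Theorem \ref{thm.top} removes this restriction.

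\begin{thm}\label{thm.tsen}
Let $X\subseteq\PP^N_\C$ be defined by forms of positive degrees $e_1,\dots,e_c$
with $\sum e_i\leq N$. Then $\C_R(s_0X)$ is contractible. Hence, for every
$m\geq1$, the space of nonzero common zeros of these forms in
$\C[t_1,\dots,t_m]^{N+1}$ is weakly contractible.
\end{thm}
\begin{proof}
By Theorem \ref{thm.top} we may take $m=1$. The scheme $Q_d(X)$ is defined in
$\PP^a$, where $a=(N+1)(d+1)-1$, by $b=\sum_i(e_id+1)$ equations. After raising
these to powers of a common degree, its underlying set is a linear section of
codimension at most $b$ of a Veronese image of $\PP^a$. By the Lefschetz theorem
\cite[Part~II, \S1.2]{GM}, the inclusion $Q_d(X)(\C)\to\PP^a(\C)$ is
$(a-b)$-connected. The same holds for its pullback
$\Sol_d(X)(\C)\to\C^{a+1}\smallsetminus\{0\}$. Finally,
$a-b=(N+1-\sum e_i)d+N-c$ tends to infinity with $d$.
\end{proof}

\begin{exam}
Let $X$ be a very general quartic threefold. It is not universally $CH_0$-trivial
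\cite{CTP}. By Theorem \ref{thm.tsen} and Proposition \ref{prop.motive}(2), the
ind-scheme $\Sol(X)$ is contractible in the classical topology but has nonzero
reduced motive.
\end{exam}

\begin{cor}\label{cor.gai}
If $U$ is a smooth retract rational complex variety, then $\C_R(\Rat(B,U))$ is
contractible for every $B$.
\end{cor}
\begin{proof}
Apply $\C_R$ to Theorem \ref{thm.retr}.
\end{proof}

For a curve $B$ and an affine target, Barlev \cite{Ba} identifies the homology of
$\Rat(B,U)$ with that of Gaitsgory's space of rational maps. Corollary
\ref{cor.gai} therefore contains the conjecture of \cite[\S1.8]{Ga} over $\C$.

\section{Some Computations}\label{sec.comp}

In this section $k=\bar k$. We compute the zero slice of a surface which is not
uniruled, and show that $\Hc$ cannot be replaced by $\Ho$ in Theorem \ref{thm.A}.

\begin{thm}\label{thm.surf}
Let $X$ be a smooth projective surface which is not uniruled, and let $I$ be the
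set of its irreducible rational curves. Consider the map
$\coprod_I\PP^1\to X$ given by their normalizations. Then in $\Hc$
\[
 s_0X\simeq X\sqcup_{\coprod_I\PP^1}\textstyle\coprod_I\ast .
\]
If $k=\C$, then $\C_R(s_0X)$ is obtained from $X(\C)$ by attaching one $3$-cell
along each rational curve.
\end{thm}
\begin{proof}
Let $F\supseteq k$ be a field, and let $x\in X(F(t))\smallsetminus X(F)$. The
image of $x$ is not a closed point of $X$. Nor is it the generic point, since $X$
is not uniruled. So it is the generic point of a curve, which is rational by
L\"uroth's theorem, and $x$ lifts uniquely to the normalization. Hence
\[
 X(F(t))=X(F)\sqcup\textstyle\coprod_I\big(\PP^1(F(t))\smallsetminus\PP^1(F)\big).
\]
By Lemmas \ref{lem.stalk} and \ref{lem.points}, $\Rat(\A^1,X)$ is the pushout in
$\Hc$ of $\coprod_I\PP^1\to X$ and the monomorphism
$\coprod_I\PP^1\to\coprod_I\Rat(\A^1,\PP^1)$. Since $\Rat(\A^1,\PP^1)\simeq\ast$,
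the result follows from Theorem \ref{thm.main}(2).
\end{proof}

\begin{exam}
A complex projective K3 surface $X$ contains infinitely many rational curves
\cite{CGL}. By Theorem \ref{thm.surf},
\[
 H_3(\C_R(s_0X),\Z)=\ker\big(\Z^{\oplus I}\to H_2(X(\C),\Z)\big)
\]
is free of infinite rank. In particular $s_0X$ is not a compact object of $\Ho$.
\end{exam}

\begin{exam}\label{ex.nis}
Let $X$ be the blowup of an abelian surface $J$ at the origin. Rational maps from
smooth varieties to $J$ are morphisms, so $J$ is a birational presheaf and
$s_0X=J$.

Suppose that $\Rat(\A^1,X)\to J$ were an equivalence in $\Ho$. Then it would be
Nisnevich locally surjective \cite[\S2, Cor.~3.22]{MV}. There would be an \'etale
map $S\to J$, a point $s$ over the origin, and $W\in\mathcal D(S)$ such that
$W\to S\to J$ lifts to $X$. The ideal of the origin would then become principal in
$\mathcal O_{W,\eta_s}$. This is impossible, since it generates the maximal ideal
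of that two-dimensional regular local ring.
\end{exam}

\end{document}
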